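# Marked length spectrum rigidity for quarter-pinched negatively curved manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Burns–Katok conjecture for 1/4-pinched manifolds, and in fact for 1/5-pinched ones, in every dimension: two such closed negatively curved manifolds with the same marked length spectrum are isometric. If one manifold has almost constant curvature, the other may be any negatively curved manifold. We also prove that every negatively curved metric is locally rigid in the $C^0$ topology. The proofs use the cross ratio at infinity to construct a volume-decreasing or energy-decreasing flow on the product of the universal covers.

## 1. Introduction

Let $M_1,M_2$ be closed connected smooth Riemannian manifolds of negative sectional curvature. They have *the same marked length spectrum* if some isomorphism $\pi_1M_1\cong\pi_1M_2$ preserves the length of the closed geodesic in every conjugacy class. Being aspherical, they then have the same dimension $n\ge2$. The Burns–Katok conjecture [BK] asserts that the isomorphism is induced by an isometry.

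Equal marked length spectra give a cross-ratio preserving map between the boundaries at infinity. Beyrer and Fioravanti [BF] showed how to extend such maps to isometries for CAT(0) cube complexes. They identified the lack of a Riemannian extension theorem as the main reason why the conjecture is open. We prove such a theorem, for equivariant maps, under a pinching hypothesis.

### Previous results

- The conjecture holds for surfaces, by Otal [O1] and Croke [Cr]. Guillarmou, Lefeuvre and Paternain [GLP] extended this to Anosov surfaces.
- It holds within a conformal class, by an argument of Katok [Ka].
- It holds when one manifold is locally symmetric, by Hamenstädt [Ha], using Besson–Courtois–Gallot [BCG].
- Guillarmou and Lefeuvre [GL] proved it in a small $C^N$ neighbourhood of any given metric, for $N>3n/2+8$; see also [GKL]. They also proved finiteness of isospectral metrics under bounds on the derivatives of the curvature.
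- For curvature at most $-1$, Biswas [Bi] proved that the universal covers are $(1,\log2)$-quasi-isometric.

The conjecture is open for $n\geq3$; see [Hu, Ca] for recent accounts. To my knowledge, it was not known under any pinching condition weaker than constant curvature.

### New results

Call a manifold *$\delta$-pinched* if its sectional curvatures lie in $[-a^2/\delta,-a^2]$ for some $a>0$, which may depend on the manifold. In the three theorems, the isometry induces the given isomorphism of fundamental groups, up to conjugation.

**Theorem A.** *Two closed $1/5$-pinched negatively curved manifolds with the same marked length spectrum are isometric.*

There is no restriction on the dimension, and the metrics need not be close to each other or to a model.

**Theorem B.** *For each $n$ there is $b_n>1$ with the following property. Let $M_2$ be a closed $n$-manifold with curvature in $[-b_n^2,-1]$. Then every closed negatively curved manifold with the same marked length spectrum is isometric to $M_2$.*

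Theorem B applies, for example, to the sufficiently pinched manifolds of Gromov–Thurston [GT] and Farrell–Jones [FJ], which carry no metric of constant curvature.

**Theorem C.** *For each $n$ and $b\ge1$ there is $\varepsilon=\varepsilon(n,b)>0$ with the following property. Let $g_0$ be a metric with curvature in $[-b^2,-1]$ on a closed $n$-manifold. Let $g$ be a negatively curved metric with*
$$e^{-2\varepsilon}g_0\le g\le e^{2\varepsilon}g_0 .$$
*If $g$ and $g_0$ give the same length to each free homotopy class, they are isometric.*

In negative curvature, this replaces the $C^N$ neighbourhood of [GL] by a $C^0$ neighbourhood of uniform size. It also removes the derivative bounds from their finiteness theorem.

**Corollary D.** *Fix $0<a\le b$. Up to isometry, only finitely many closed manifolds with curvature in $[-b^2,-a^2]$ have a given marked length spectrum.*

We do not prove the conjecture for arbitrary pairs of negatively curved metrics.

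### Method

On $\mathbb R^n\times\mathbb R^n$, the field $W=(x-y,\,y-x)$ has nonnegative divergence along every $n$-plane. We construct an equivariant analogue on the product of the two universal covers. If the manifolds were not isometric, the flow of $-W$ would decrease the volume of the graph of a homotopy equivalence at a fixed positive rate forever, which is impossible.

Several ingredients are borrowed. The functions $f$ and $D$ of §2 are those of Biswas [Bi]. Taking a first moment over the unit sphere recalls the Steiner point, the barycentres of [BCG] and the projections of Burago–Ivanov [BI]. Testing cycles against an ambient vector field goes back to Lawson–Simons [LS]. The new ingredients are the differential inequality (P1) in §3 and its solution by a sup-convolution over the boundary at infinity.

## 2. Comparing points of the two spaces

From now on $M_1=X/\Gamma$ and $M_2=Y/\Gamma$ have the same marked length spectrum, where $X,Y$ are the universal covers. Give $N=(X\times Y)/\Gamma$ the product metric. We identify $\Gamma$-invariant objects on $X\times Y$ with objects on $N$.

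We use the following standard facts, stated for $Y$ with curvature in $[-a^2b^2,-a^2]$. The same notation is used in $X$.

**Busemann functions** [HI]. The function $B_\xi(y,y')=\lim_{z\to\xi}(d(y,z)-d(y',z))$ is $C^2$ in $y$. Its gradient $\nu_\xi(y)$ is the unit vector pointing away from $\xi$, and $\xi\mapsto\nu_\xi(y)$ is a homeomorphism onto the unit sphere $S_yY$. Its Hessian vanishes on $\nu_\xi$ and has eigenvalues in $[a,ab]$ on $\nu_\xi^\perp$.

**Gromov products** [Bo]. For $\xi\ne\eta$ we have $(\xi|\eta)_y\ge0$, with equality exactly when $y$ lies on the line from $\xi$ to $\eta$. Moreover
$$2(\xi|\eta)_y-2(\xi|\eta)_{y'}=B_\xi(y,y')+B_\eta(y,y'),\qquad e^{-a(\xi|\eta)_y}\ge\sin\tfrac12\angle_y(\xi,\eta).\tag{1}$$

**Cross ratios** ([O2]; [Bi, Theorem 5.1]). Since the marked length spectra agree, the equivariant homeomorphism $\partial X\to\partial Y$ preserves
$$(\xi|\eta)+(\xi'|\eta')-(\xi|\eta')-(\xi'|\eta)$$
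for all quadruples of distinct points. We use this homeomorphism to identify the boundaries.

Put $\Delta(\xi,\eta)=2(\xi|\eta)_y-2(\xi|\eta)_x$. For distinct $\xi,\eta,\zeta$ define
$$f_\xi(x,y)=\tfrac12\big(\Delta(\xi,\eta)+\Delta(\xi,\zeta)-\Delta(\eta,\zeta)\big).$$
Because cross ratios agree, this is independent of $\eta$ and $\zeta$. It is continuous and $\Gamma$-invariant in $(\xi,x,y)$, and
$$f_\xi(x,y)+f_\eta(x,y)=2(\xi|\eta)_y-2(\xi|\eta)_x,\tag{2}$$
$$f_\xi(x,y)-f_\xi(x',y')=B_\xi(y,y')-B_\xi(x,x').\tag{3}$$
In particular $\nabla f_\xi=(-\nu_\xi(x),\nu_\xi(y))$. Set
$$D(x,y)=\max_\xi f_\xi(x,y).$$

**Lemma 1.**

(a) *We have $\min_\xi f_\xi=-D$, so $D\ge0$. If $f_\xi(x,y)=D(x,y)$ and $\nu_\eta(y)=-\nu_\xi(y)$, then $f_\eta(x,y)=-D(x,y)$ and $\nu_\eta(x)=-\nu_\xi(x)$.*

(b) *$|d(y,y')-d(x,x')|\le D(x,y)+D(x',y')$.*

(c) *The sublevel sets of $D$ in $N$ are compact.*

(d) *If every $x$ admits a $y$ with $D(x,y)=0$, there is an equivariant isometry $X\to Y$.*

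*Proof.* (a) Apply (2) to a maximiser $\xi$ and its antipode $\eta$ at $y$. This gives $\min f\le-\max f$. Applying it to a minimiser and its antipode at $x$ gives the reverse inequality. Hence, for the first pair, $f_\eta=-D$ and $(\xi|\eta)_x=0$.

(b) Use (3), the bound $|f_\xi|\le D$, and $\max_\xi B_\xi(y,y')=d(y,y')$.

(c) Take a continuous equivariant map $F:X\to Y$. Then $D(x,Fx)$ is bounded, and $d(y,Fx)\le D(x,y)+D(x,Fx)$.

(d) By (b), $y$ is unique and $x\mapsto y$ is an equivariant isometric embedding. Its image is closed by completeness and open by invariance of domain. ∎

## 3. Potentials

Integrals in $w$ are taken over the unit sphere with its rotation-invariant probability measure. Thus $n\int\langle Aw,w\rangle\,dw=\operatorname{tr}A$.

Let $u(x,y,w)$ be a locally Lipschitz function on an open subset of $X\times SY$. Its gradient has three components: $\nabla_xu$, the spherical gradient $\nabla_wu$, and the gradient $p\in T_yY$ obtained by moving $y$ and transporting $w$ parallelly. Write
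$$p=p_1w+p_\perp,\qquad p_\perp\perp w.$$
The *first moment* of $u$ is the vector field
$$V(x,y)=n\int_{S_yY}u(x,y,w)\,w\,dw\in T_yY.$$

**Definition.** Let $\kappa,D_0>0$. A *$\kappa$-potential for $Y$ at level $D_0$* is a $\Gamma$-invariant locally Lipschitz function $u$, defined where $D(x,y)<D_1$ for some $D_1>D_0$, such that:

- **(P1)** For some $\delta>0$, almost everywhere,
$$|\nabla_xu|\le1,\qquad 2\kappa(p_1-1)-|p_\perp|^2\ge\delta|\nabla_wu|^2 .$$
- **(P2)** $u(x,y,\cdot)$ is nonconstant whenever $D(x,y)>0$.
- **(P3)** $\langle V(x,y),\nu_\xi(y)\rangle>0$ whenever $f_\xi(x,y)=D(x,y)=D_0$.
- **(P4)** The compact set $\Omega=\{D\le D_0\}\subset N$ contains the graph of a smooth equivariant map $F_0:X\to Y$.

A potential for $X$ is defined by exchanging $X$ and $Y$. This replaces $f$ by $-f$ and leaves $D$ unchanged.

We record four elementary facts.

**Derivative.** Put $G=(\nabla_xu,p)$. Differentiating under the integral in a parallel frame gives, for almost every $(x,y)$,
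$$\nabla_\zeta V=n\int\langle G,\zeta\rangle\,w\,dw\qquad(\zeta\in T_xX\oplus T_yY).\tag{4}$$

**Smoothing.** Let $W$ be a Lipschitz vector field near a compact subset of $N$. Mollifying in charts and using a partition of unity gives smooth fields $W_j$ converging uniformly to $W$. Uniformly on the compact set, $\nabla W_j(z)$ is within $o(1)$ of an average of the parallel transports of $\nabla W(z')$, over points $z'$ at distance $o(1)$ from $z$. So the almost-everywhere inequalities below, which are linear in $\nabla W$, hold everywhere for $W_j$ with an error tending to zero. If $W$ is tangent to $Y$, we can take $W_j$ tangent to $Y$, since the product splitting is parallel.

**Trapping.** Along the flow of a smooth field $-W$, the right derivative of $D=\max_\xi f_\xi$ is the maximum of $-df_\xi(W)$ over the maximisers $\xi$. Suppose that
$$df_\xi(W)>0\quad\text{whenever } f_\xi=D=D_0.\tag{5}$$
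Then the flow of $-W$ keeps $\Omega$ inside itself for all positive time. By compactness, (5) persists under small uniform perturbations of $W$.

**Gap.** Let $\sigma(x,y)$ be the variance of $u(x,y,\cdot)$ on the sphere. It is continuous, and the Poincaré inequality gives
$$\int|\nabla_wu|^2\,dw\ge\sigma.\tag{6}$$
Suppose there is no equivariant isometry $X\to Y$. By Lemma 1(d) and (P2), the compact set $\Omega\cap\{\sigma=0\}$ does not project onto $M_1$. Hence there are a nonempty open set $O\subset M_1$ and $\sigma_0>0$ such that
$$\sigma\ge\sigma_0\quad\text{on the part of }\Omega\text{ lying over }O.\tag{7}$$

## 4. Potentials force rigidity

Below, $\alpha$ denotes a positive constant depending on the potentials.

**Proposition 2.** *If $X$ and $Y$ both have $1$-potentials at the same level, they are equivariantly isometric.*

*Proof.* Let $u$ be the potential for $Y$, with first moment $V$. Let $V'$ be the first moment of the potential for $X$, and put $W=(V',V)$.

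Let $P\subset T_xX\oplus T_yY$ be an $n$-plane and $\Pi$ the orthogonal projection onto it. Write $\operatorname{div}_PV=\sum_i\langle\nabla_{\zeta_i}V,\zeta_i\rangle$, where $(\zeta_i)$ is an orthonormal basis of $P$. Regard $w\in S_yY$ as the vector $(0,w)$. By (4),
$$\operatorname{div}_PV=n\int\langle G,\Pi w\rangle\,dw .$$
Since $2\Pi-I$ is an isometry,
$$2\langle G-w,\Pi w\rangle=\langle G-w,w\rangle+\langle G-w,(2\Pi-I)w\rangle\ge p_1-1-|G-w|.$$
By (P1) with $\kappa=1$, we have $p_1\ge1$ and
$$p_1^2-|G-w|^2=2p_1-1-|\nabla_xu|^2-|p_\perp|^2\ge\delta|\nabla_wu|^2 .$$
As $G$ is bounded near $\Omega$, it follows that $p_1-|G-w|\ge2\alpha|\nabla_wu|^2$. Therefore
$$\langle G,\Pi w\rangle\ge\langle w,\Pi w\rangle-\tfrac12+\alpha|\nabla_wu|^2.$$

Let $\operatorname{tr}_X\Pi$ and $\operatorname{tr}_Y\Pi$ be the traces of the two diagonal blocks of $\Pi$. Integrate, use (6), and argue in the same way for $V'$:
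$$\operatorname{div}_PV\ge\operatorname{tr}_Y\Pi-\tfrac n2+\alpha\sigma,\qquad \operatorname{div}_PV'\ge\operatorname{tr}_X\Pi-\tfrac n2 .$$
The two traces add up to $n$. So at almost every point near $\Omega$,
$$\operatorname{div}_PW\ge\alpha\sigma\quad\text{for every $n$-plane }P.\tag{8}$$

Next suppose $f_\xi=D=D_0$, and let $\eta$ be the antipode of $\xi$ at $y$. By Lemma 1(a), $\eta$ maximises $-f$ and
$$df_\xi(W)=\langle V,\nu_\xi(y)\rangle+\langle V',\nu_\eta(x)\rangle .$$
Both terms are positive by (P3). Thus $W$ satisfies (5).

Assume there is no equivariant isometry, and take $O,\sigma_0$ as in (7). Put $\beta=\alpha\sigma_0\operatorname{vol}(O)>0$. Let $\Sigma_0\subset\Omega$ be the graph of $F_0$, a closed $n$-manifold. Choose $\epsilon>0$ with $\epsilon\operatorname{vol}(\Sigma_0)\le\beta/2$. By smoothing, there is a smooth field $\widetilde W$ satisfying (5) and $\operatorname{div}_P\widetilde W\ge\alpha\sigma-\epsilon$ on $\Omega$.

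Let $\Sigma_t\subset\Omega$, for $t\ge0$, be the image of $\Sigma_0$ under the flow of $-\widetilde W$. The projection $\Sigma_t\to M_1$ is $1$-Lipschitz. It is onto, because it has degree one modulo $2$. So the part of $\Sigma_t$ over $O$ has volume at least $\operatorname{vol}(O)$. The first variation formula gives
$$\frac d{dt}\operatorname{vol}(\Sigma_t)=-\int_{\Sigma_t}\operatorname{div}_{T\Sigma_t}\widetilde W\le-\beta+\epsilon\operatorname{vol}(\Sigma_t).$$
By the choice of $\epsilon$, the volume decreases at rate at least $\beta/2$ for all $t\ge0$. This is a contradiction. ∎

If $\kappa$ is small, one potential suffices. We then use energy in place of volume, together with a reverse Poincaré inequality.

**Lemma 3.** *There is $\kappa_n\in(0,1]$ such that, for every $n\times n$ matrix $L$, the function $\rho(w)=|L^Tw|$ on the unit sphere satisfies*
$$\kappa_n\int|\nabla\rho|^2\,dw\le\tfrac12\operatorname{Var}\rho .$$

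*Proof.* We may assume $\max\rho=1$. Then $|\nabla\rho|\le1$ and $\operatorname{Var}(\rho^2)\le4\operatorname{Var}\rho$. The function $\rho^2$ is a constant plus a spherical harmonic of degree two.

If $\min\rho\ge\frac12$, then
$$\int|\nabla\rho|^2\le\int|\nabla(\rho^2)|^2=2n\operatorname{Var}(\rho^2)\le8n\operatorname{Var}\rho.$$
Otherwise $\rho^2$ has oscillation at least $3/4$. Norms on the harmonics of degree two are equivalent, so $\operatorname{Var}(\rho^2)$ is at least a positive constant depending on $n$. Since $|\nabla\rho|\le1$, the inequality follows in this case too. ∎

**Proposition 4.** *If $Y$ has a $\kappa_n$-potential, then $X$ and $Y$ are equivariantly isometric.*

*Proof.* Write $\kappa=\kappa_n$. Let $L:T_xX\to T_yY$ be linear and let $(e_i)$ be an orthonormal basis of $T_xX$. Put
$$\rho=|L^Tw|,\qquad E=\frac1n\sum_i|Le_i|^2=\int\rho^2\,dw,\qquad \Lambda(L)=-\frac2n\sum_i\langle\nabla_{(e_i,Le_i)}V,Le_i\rangle .$$
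We have $LL^Tw=\rho^2w+\rho\nabla\rho$ and $2\rho|p_\perp||\nabla\rho|\le\rho^2|p_\perp|^2/\kappa+\kappa|\nabla\rho|^2$. So (4) and (P1) give
$$\begin{aligned}\Lambda(L)&=-2\int\big(\langle\nabla_xu,L^Tw\rangle+\langle p,LL^Tw\rangle\big)\,dw\\&\le\int\Big(2\rho-2\rho^2-\frac\delta\kappa\rho^2|\nabla_wu|^2+\kappa|\nabla\rho|^2\Big)dw.\end{aligned}$$
Now $2\rho-2\rho^2=1-\rho^2-(1-\rho)^2$ and $\operatorname{Var}\rho\le\int(1-\rho)^2$. By Lemma 3,
$$\Lambda(L)\le1-E-\int\Big(\tfrac12(1-\rho)^2+\frac\delta\kappa\rho^2|\nabla_wu|^2\Big)dw .$$
The integrand is at least $\alpha|\nabla_wu|^2$, with $\alpha$ independent of $L$. For $\rho\ge\frac12$ this follows from its second term. For $\rho<\frac12$ it follows from its first term, since $\nabla_wu$ is bounded. Hence, by (6),
$$\Lambda(L)\le1-E-\alpha\sigma.\tag{9}$$

Assume there is no equivariant isometry, and take $O,\sigma_0$ as in (7). Given $\epsilon\in(0,1)$, choose a smoothing $\widetilde V$ of $V$, tangent to $Y$, that satisfies (5) and satisfies (9) with error at most $\epsilon(1+E)$. Starting from $F_0$, solve
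$$\partial_tF_t(x)=-\widetilde V(x,F_t(x)).$$
The maps $F_t$ are smooth and equivariant, and their graphs stay in $\Omega$. Their energy densities $E_t=|dF_t|^2/n$ satisfy
$$\partial_tE_t\le1+\epsilon-\alpha\sigma_0\mathbf 1_O-(1-\epsilon)E_t .$$
For $\epsilon$ small and $t$ large, the mean of $E_t$ over $M_1$ is therefore less than $1$.

On the other hand, by Lemma 1(b), $F_t$ maps each geodesic segment of length $T$ to a curve of length at least $T-2D_0$. Average over initial vectors using the flow-invariant Liouville measure, and let $T\to\infty$. The mean of $|dF_t(v)|$ over $SM_1$ is then at least $1$. So is the mean of $|dF_t(v)|^2$, which equals the mean of $E_t$. This is a contradiction. ∎

## 5. Potentials from pinching

Fix $b\ge1$ and $\kappa>0$. For $-1<c\le1$ and $m>0$, put
$$Q(c,m,\theta)=(\theta-1)(b-\theta)+(c\theta-m)^2+\frac{2\kappa m^2}{1+c}-2\kappa\theta m .$$
Call $(c,m)$ *admissible* if $Q(c,m,\theta)<0$ for all $\theta\in[1,b]$. For each $\theta$, the function $Q$ is convex in $(c,m)$. So the admissible set is convex.

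A *$(b,\kappa)$-profile* is a continuous function $m:[c_0,1]\to(0,\infty)$, with $-1<c_0<0$, whose graph is admissible and which satisfies
$$\int_{c_0}^0\frac{dc}{m(c)}>\log2.\tag{10}$$
Its *size* is $I=\int_0^1dc/m(c)$.

**Proposition 5.** *Let $Y$ have curvature in $[-a^2b^2,-a^2]$. If there is a $(b,\kappa)$-profile of size $I$, then $Y$ has a $\kappa$-potential at level $D_0=(I+\log2)/(2a)$.*

*Proof.* Extend $m$ by the constant $m(c_0)$ to $[-1,c_0]$. Put
$$\psi(c)=-\frac1a\int_c^1\frac{dt}{m(t)},\qquad u(x,y,w)=\max_\xi\Big(f_\xi(x,y)+\psi\big(\langle\nu_\xi(y),w\rangle\big)\Big).$$
The function $\psi$ is $C^1$ and strictly increasing, with $\psi(1)=0$ and $\psi(0)=-I/a$. The function $u$ is $\Gamma$-invariant. It is Lipschitz, being a maximum of $C^1$ functions with uniformly bounded gradients. Let $D_1=-\psi(c_0)/2$. By (10), $D_1>D_0$.

*(P1).* Suppose that $D(x,y)<D_1$ and that $u$ is differentiable at $(x,y,w)$. Let $\xi$ attain the maximum defining $u$. The gradient of $u$ is then that of the term indexed by $\xi$. In particular $|\nabla_xu|=1$.

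Write $\nu=\nu_\xi(y)$ and $w=c\nu+se$, where $s\ge0$ and $e\perp\nu$ is a unit vector. Testing the maximum at the point $\eta$ with $\nu_\eta(y)=w$ gives
$$-D\le u\le D+\psi(c).$$
Hence $c>c_0$.

Put $m=m(c)$, $U=a^{-1}\operatorname{Hess}B_\xi$ and $\theta=\langle Ue,e\rangle\in[1,b]$. Then
$$p=\nu+\frac sm\,Ue,\qquad|\nabla_wu|=\frac s{am}.$$
Since $1-c=s^2/(1+c)$,
$$p_1-1=s^2\Big(\frac\theta m-\frac1{1+c}\Big).$$
The vector $p_\perp$ is the orthogonal sum
$$p_\perp=\frac sm(c\theta-m)(-s\nu+ce)+\frac sm(Ue-\theta e).$$
The operator $(U-1)(b-U)$ is nonnegative on $\nu^\perp$, so $|Ue-\theta e|^2\le(\theta-1)(b-\theta)$. Combining these formulas,
$$2\kappa(p_1-1)-|p_\perp|^2\ge-\frac{s^2}{m^2}\,Q(c,m,\theta)=-a^2Q(c,m,\theta)\,|\nabla_wu|^2 .$$
By compactness, $-Q(c,m(c),\theta)$ has a positive lower bound on $[c_0,1]\times[1,b]$. This proves (P1).

*(P2).* We have $\max_wu=D$. Moreover $u(x,y,w)=D$ only if the point $\xi$ with $\nu_\xi(y)=w$ has $f_\xi=D$. So if $u(x,y,\cdot)$ is constant, then $f_\xi=D$ for all $\xi$. Lemma 1(a) then gives $D=0$.

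*(P3).* We prove the inequality at every level $D\ge D_0$. Fix $(x,y)$ and $\xi_0$ with $f_{\xi_0}=D\ge D_0$, and put $\nu_0=\nu_{\xi_0}(y)$. For $\langle w,\nu_0\rangle>0$, let $w'=w-2\langle w,\nu_0\rangle\nu_0$ be the reflection of $w$. We claim that
$$u(w)\ge u(w').\tag{11}$$
Let $\xi$ attain the maximum defining $u(w')$. If $\langle\nu_\xi,\nu_0\rangle\ge0$, then $\langle\nu_\xi,w\rangle\ge\langle\nu_\xi,w'\rangle$, and (11) follows. Otherwise $\angle_y(\xi,\xi_0)>\pi/2$. By (1) and (2),
$$u(w')\le f_\xi\le2(\xi|\xi_0)_y-D\le\frac{\log2}a-D\le D+\psi(0)\le u(w).$$
The fourth inequality is the assumption $D\ge D_0$. The last comes from testing at $\xi_0$.

At $w=\nu_0$, inequality (11) is strict: $u(\nu_0)=D$, whereas $u(-\nu_0)<D$ because $f=-D$ at the antipode of $\xi_0$. By continuity,
$$\langle V,\nu_0\rangle=n\int_{\langle w,\nu_0\rangle>0}\big(u(w)-u(w')\big)\langle w,\nu_0\rangle\,dw>0 .$$

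*(P4).* Take any smooth equivariant map $X\to Y$. Its graph lies in $\{D\le D_2\}$ for some $D_2\ge D_0$. Let $\widetilde V$ be a close smooth approximation of $V$, tangent to $Y$. By the preceding step and compactness, $df_\xi(\widetilde V)$ has a positive lower bound on the set where $D_0\le f_\xi=D\le D_2$. So the flow of $-\widetilde V$ carries the graph into $\Omega$ in finite time. It fixes $x$, so the image is again a graph. ∎

It remains to find profiles.

**Lemma 6.**

(a) *There is a $(9/4,1)$-profile of every size in $[1,7/2]$.*

(b) *For each $\kappa\in(0,1]$ there is a $(b,\kappa)$-profile for some $b>1$.*

*Proof.* (a) Let $b=9/4$ and $\kappa=1$. Then
$$Q=-(1-c^2)\theta^2+\big(1+b-2(1+c)m\big)\theta-b+\frac{3+c}{1+c}\,m^2 .$$
For $|c|<1$ this is a concave quadratic in $\theta$, with discriminant
$$\tfrac{25}{16}+9c^2-13(1+c)m+16m^2 .$$
The following four points are therefore admissible. The decimals are exact.

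| Point | $(c,m)$ | Discriminant |
|---|---|---|
| $A_1$ | $(-0.15,\ 0.26)$ | $-0.0264$ |
| $A_2$ | $(0,\ 0.15)$ | $-0.0275$ |
| $A_3$ | $(0,\ 0.65)$ | $-0.1275$ |
| $A_4$ | $(0.5,\ 0.25)$ | $-0.0625$ |

For $c=1$, $Q$ is affine in $\theta$, and it equals $\theta^2-4\theta m+2m^2$ at $\theta=1$ and $\theta=9/4$. Both values are negative for $m=3/4$ and for $m=3/2$. So $A_5=(1,3/4)$ and $A_6=(1,3/2)$ are admissible. By convexity, so is the convex hull of all six points.

On $[-0.15,0]$, use the segment $A_1A_2$ as the graph of $m$. By Jensen's inequality, the integral in (10) is at least $0.15/0.205>0.73>\log2$.

On $[0,1]$, the broken line $A_2A_4A_5$ gives a profile of size at least $0.5/0.2+0.5/0.5=7/2$, again by Jensen's inequality. Along the segment $A_3A_6$, the integral of $1/m$ is $\log(30/13)/0.85<0.99$. Replacing a very short initial piece of this segment by a segment starting at $A_2$ gives a profile of size less than $1$. Convex combinations of these two profiles are profiles, and they realise every intermediate size.

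(b) For $b=1$ we have $\theta=1$ and
$$Q=(c-m)^2-2\kappa m\Big(1-\frac m{1+c}\Big).$$
With $\mu=\kappa/4$, this is negative at $(-\mu,\mu)$, $(0,\mu)$ and $(1,1)$. These three points remain admissible for $b>1$ close to $1$. The broken line through them is a profile, since the integral in (10) equals $1$. ∎

**Proof of Theorem A.** Put $b=9/4$, so that $b^2>5$. For $i=1,2$, choose $a_i$ such that $M_i$ has curvature in $[-a_i^2b^2,-a_i^2]$.

By Lemma 1(b), corresponding distances in $\Gamma$-orbits in $X$ and $Y$ differ by a bounded amount. So $X$ and $Y$ have the same exponential volume growth rate. By volume comparison, this rate lies in $[(n-1)a_i,(n-1)a_ib]$ for both $i$. Hence $1/b\le a_1/a_2\le b$.

Since
$$\frac{7/2+\log2}{1+\log2}>\frac94,$$
we can choose $I_1,I_2\in[1,7/2]$ with $(I_1+\log2)/a_1=(I_2+\log2)/a_2$. Lemma 6(a) and Proposition 5 give $1$-potentials for $X$ and $Y$ at the same level. Proposition 2 applies. ∎

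**Proof of Theorem B.** Take $b_n$ from Lemma 6(b) with $\kappa=\kappa_n$. Proposition 5 gives a $\kappa_n$-potential for $Y$, and Proposition 4 applies. ∎

## 6. Potentials from proximity

In this section $Y$ has curvature in $[-b^2,-1]$, with $b$ arbitrary. We construct a potential on a thin sublevel set of $D$.

**Proposition 7.** *There is $r=r(n,b,\kappa)>0$ with the following property. If a smooth equivariant map $F_0:X\to Y$ satisfies $D(x,F_0x)\le r$ for all $x$, then $Y$ has a $\kappa$-potential.*

*Proof.* Take $r<1$ and put $D_0=\sqrt r$ and $D_1=2D_0$. Then (P4) holds. Implied constants depend only on $b$, and $r$ is decreased as needed. On $\{D<D_1\}$ define
$$u(x,y,w)=\max_{\xi:\ \langle\nu_\xi(y),w\rangle\ge0}\ \ \min_{Z\perp w,\ |Z|\le1}f_\xi(x,\exp_yZ).$$

*Location of the extrema.* Let $s=s(\xi)$ be the length of the component of $\nu_\xi(y)$ orthogonal to $w$. Since $\operatorname{Hess}B_\xi\le b$, the inner minimum is at most $f_\xi(x,y)-s^2/(2b)$. Let $\xi_w$ be the point with $\nu_{\xi_w}(y)=w$. For $\xi=\xi_w$, the inner minimum equals $f_{\xi_w}(x,y)$, by convexity. Thus every maximising $\xi$ satisfies
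$$f_{\xi_w}(x,y)\le u(x,y,w)\le f_\xi(x,y)-\frac{s^2}{2b}.\tag{12}$$
It follows that $s^2\le4bD$ and $|\nu_\xi(y)-w|=O(\sqrt{D_0})$.

The constraint on $\xi$ is therefore inactive. The inner minima are uniformly Lipschitz in $(x,y,w)$, so $u$ is locally Lipschitz.

The inequality $\operatorname{Hess}e^{B_\xi}\ge e^{B_\xi}\operatorname{Id}$ gives, for $Z\perp w$,
$$e^{B_\xi(\exp_yZ,\,y)}\ge\cosh|Z|-s\sinh|Z|.$$
For a minimising $Z$ the left side is at most $1$, so $\tanh(|Z|/2)\le s$. Hence $|Z|=O(\sqrt{D_0})$. In particular, the minimum is attained in the interior of the ball.

*(P1).* Let $u$ be differentiable at $(x,y,w)$, and fix a maximising $\xi$. Along a variation $(x_t,y_t,w_t)$, transport vectors $Z\perp w$ by $\nabla_tZ=-\langle Z,\nabla_tw\rangle w$. This identifies the domains of the inner minima. Let $\ell_Z$ be the resulting differential of $f_\xi(x,\exp_yZ)$.

In every direction, $du$ is at least the minimum of $\ell_Z$ over the minimisers $Z$. By the separation theorem, $du$ lies in the convex hull of these $\ell_Z$. The conditions in (P1) are convex, so it suffices to check them for each such $\ell_Z$. The $x$-component of $\ell_Z$ has norm $1$.

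Identify tangent spaces along $t\mapsto\exp_y(tZ)$ by parallel transport. Put $\nu'=\nu_\xi(\exp_yZ)$. Let $J_0e$ and $J_1e$ be the values at $t=1$ of the Jacobi fields with initial data $(e,0)$ and $(0,e)$ respectively. Minimality of $Z$ gives $J_1^T\nu'=\lambda w$ for some $\lambda\in\mathbb R$. The horizontal and spherical components of $\ell_Z$ are then
$$p=J_0^T\nu'\qquad\text{and}\qquad-\lambda Z.$$

The Jacobi equation reads $J''=R(t)J$, where $R(t)$ is symmetric, $\|R(t)\|\le b^2|Z|^2$ and $\langle R(t)w,w\rangle\ge|Z|^2$. Thus
$$J_1=\operatorname{Id}+O(|Z|^2),\qquad J_0=\operatorname{Id}+\int_0^1(1-t)R(t)\,dt+O(|Z|^4).$$
Since $\nu'$ is a unit vector close to $w$, we obtain $\lambda=1+O(|Z|^2)$ and $\nu'=w+O(|Z|^2)$. Hence $\langle\nu',w\rangle=1+O(|Z|^4)$, and
$$p_1\ge1+\tfrac12|Z|^2-O(|Z|^4),\qquad|p_\perp|=O(|Z|^2).$$
For small $r$, (P1) holds with $\delta=\kappa/2$.

*(P2).* By (12), $\max_wu=D$, and $u(x,y,w)=D$ forces $s=0$ and $f_{\xi_w}=D$. If this holds for all $w$, then $D=0$ by Lemma 1(a).

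*(P3).* Suppose $D(x,y)=D_0$, and put $Z_0=-\exp_y^{-1}(F_0x)$. By Lemma 1(b), $|Z_0|\le2D_0$. By (3) and Taylor's formula, uniformly in $\xi$,
$$f_\xi(x,y)=\langle\nu_\xi(y),Z_0\rangle+O(D_0^2).$$
Inserting this in (12) gives $u=\langle w,Z_0\rangle+O(D_0^{3/2})$. Hence $V=Z_0+O(nD_0^{3/2})$. If $f_\xi(x,y)=D_0$, then
$$\langle V,\nu_\xi(y)\rangle=D_0+O(nD_0^{3/2}),$$
which is positive for small $r$. ∎

**Proof of Theorem C.** Let $X$ and $Y$ be the universal cover with the metrics $g$ and $g_0$ respectively. Write $o(1)$ for a quantity bounded by a function of $\varepsilon$ alone that tends to $0$ with $\varepsilon$. By Propositions 7 and 4, with $F_0$ the identity, it suffices to show that
$$h_\xi(z):=f_\xi(z,z)=o(1)$$
for all $\xi$ and $z$. Distances below are measured in $Y$.

*Step 1: corresponding lines are close.* Let $\gamma$ be a unit-speed $X$-line and $\ell$ the $Y$-line with the same endpoints. By the Morse lemma, $H=\sup_td(\gamma(t),\ell)$ is finite. By the CAT(0) inequality, $\gamma(t)$ is within $o(1)$ of the $Y$-midpoint of $\gamma(t-1)$ and $\gamma(t+1)$.

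Along unit-speed $Y$-geodesics, $\phi=\sinh d(\cdot,\ell)$ satisfies $\phi''\ge\phi$ in the sense of distributions. So $\phi\le\sinh H/\cosh\frac12$ at that midpoint. Hence
$$\sinh(H-o(1))\le\frac{\sinh H}{\cosh\frac12},$$
which forces $H=o(1)$. The projection of $\gamma$ to $\ell$ is onto, so the two lines are at Hausdorff distance $o(1)$.

*Step 2: $h_\xi$ is almost constant on unit balls.* Take $z,z'$ on a $Y$-line ending at $\xi$, with $z'$ nearer to $\xi$ and $d(z,z')=t\in[1,2]$. Then $B_\xi(z,z')=t$ in $Y$. By Step 1, $B_\xi(z,z')=\pm t+o(1)$ in $X$. The sign is constant along the line by continuity, and it is positive because the line runs to $\xi$. By (3), $h_\xi(z)-h_\xi(z')=o(1)$.

The function $h_\xi$ is $3$-Lipschitz for small $\varepsilon$. The $Y$-rays to $\xi$ from any two points at distance at most $1$ come within $O(e^{-T})$ of each other after time $T$. So for such points and all large $T$,
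$$|h_\xi(z)-h_\xi(z')|\le T\cdot o(1)+O(e^{-T}).$$
Letting $T\to\infty$ slowly as $\varepsilon\to0$, the right side is $o(1)$.

*Step 3.* Given $z$ and $\xi$, choose $\eta,\zeta$ so that the three directions at $z$ make pairwise angles $2\pi/3$ in $Y$. By comparison with the hyperbolic plane, each of the three $Y$-lines joining these boundary points passes within distance $1$ of $z$.

On the line from $\xi$ to $\eta$, equation (2) and Step 1 give $h_\xi+h_\eta=o(1)$. By Step 2 the same holds at $z$, and likewise for the other two pairs. Hence $h_\xi(z)=o(1)$. ∎

**Proof of Corollary D.** By [O1, Cr] we may assume $n\ge3$, and by scaling that $a=1$. Consider a sequence of such manifolds.

Their injectivity radii are equal, being half the length of the shortest closed geodesic. Their volumes are at most a dimensional constant times their common simplicial volume [G1]. So their diameters are bounded. By the Cheeger–Gromov compactness theorem [Pe], a subsequence is represented by smooth metrics on one manifold that converge in $C^0$.

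The markings of these metrics differ by elements of $\operatorname{Out}(\Gamma)$, which is finite for closed negatively curved manifolds of dimension at least $3$ [G2, §5.4]. Along a further subsequence, the metrics therefore give the same length to each free homotopy class. By Theorem C, all but finitely many members of this subsequence are isometric to each other. So there is no infinite sequence of pairwise non-isometric examples. ∎
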